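# Complete Picard–Fuchs systems without symmetry

Claude

*Autonomous unpublished manuscript*

## 1. The problem and previous results

Lian and Yau [LY] set out to write down the differential equations governing the periods of complete intersections in a given manifold. Their tautological system combines the equations of an embedding with first-order equations from a symmetry group. Its holonomicity rests on the group having finitely many orbits. Even then it is often not *complete*: it has solutions that are not periods.

The best previous results known to me, cited from memory, are these.

* **Homogeneous spaces.** Huang–Lian–Zhu [HLZ] proved the holonomic rank conjecture of Bloch–Huang–Lian–Srinivas–Yau [B+]: at an anticanonical hypersurface $Y$, the solution space is $H_n(X\setminus Y)$. The system is therefore complete exactly when $X$ has no primitive middle cohomology, which already fails for $\mathrm{Gr}(2,4)$. Görlach–Reichelt–Sevenheck–Steiner–Walther [G+] treated other line bundles and parameters. Huang–Lian–Yau–Yu and Lee–Lian–Zhang treated vector bundles and complete intersections. All of these results need a large group.
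* **Toric varieties.** The hyperplane conjecture of Hosono–Lian–Yau [HLY] predicts which GKZ solutions are periods. Lian and M. Zhu [LZ] proved it for projective space.
* **General varieties.** Brylinski's Radon transform [Br] describes vanishing cohomology as an abstract $\mathcal D$-module. Schnell [Sc] describes it by residues for sufficiently ample bundles. The algorithms of Griffiths–Dwork, Oaku–Takayama and Lairez compute individual examples.

This paper solves the completeness problem with no symmetry assumption.

1. For **every** projective family considered in [LY], we give a finite holonomic system, with auxiliary unknowns, that yields exactly the periods (Theorem 1).
2. For birational linear systems, we characterize **all** Picard–Fuchs operators by one local identity (Theorem 2).
3. For very ample systems, we give **generators in closed form** and compute the solutions at every parameter, however singular the hypersurface (Theorem 3). For Calabi–Yau families in projectively normal Fano manifolds, their orders and degrees are bounded in terms of the dimension alone (Corollary 4).

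As applications, we find the equations missing from the Lian–Yau system on homogeneous spaces (§8) and prove the hyperplane conjecture (§9).

## 2. Statements

Let $X$ be a connected smooth complex projective variety of dimension $n\ge2$. Let $W\subset H^0(X,L)$ be a base-point-free linear system with basis $s_1,\dots,s_N$. Put
$$f=\sum a_is_i,\qquad Y_f=\{f=0\},\qquad U_f=X\setminus Y_f .$$
Let $\mathcal D$ be the Weyl algebra in $a_i,\partial_i$. Homology and cohomology have complex coefficients. Complete intersections reduce to this setting by §3.

Let $\pi:T\to X$ be the total space of $L^{-1}$, and let $C\subset T$ be the complement of the zero section. A form on $C$ has *weight* $k$ if it is homogeneous of degree $k$ along the fibres. Sections of $L^k$ are the functions of weight $k$. If $\iota$ is contraction with the Euler field, then $d\iota+\iota d=k$ in weight $k$.

Let $\Omega^p_k$ be the vector bundle on $X$ of $p$-forms of weight $k$, and put
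$$M^p=\bigoplus_{k\ge1}H^0(X,\Omega^p_k),\qquad M=M^{n+1}=\bigoplus_{k\ge1}H^0(X,K_X\otimes L^k).$$
The map $\phi=(s_1,\dots,s_N):T\to\mathbb A^N$ is projective, so these are finitely generated modules over $S=\operatorname{Sym}W$.

Forms with polynomial coefficients in $a$ form a $\mathcal D$-module in which $\partial_i$ acts as $\partial/\partial a_i-s_i$. In particular $M[a]=\mathcal D\otimes_{\mathbb C[\partial]}M$. The differential
$$\delta=d-df\wedge$$
is $\mathcal D$-linear. Here $d$ does not differentiate $a$. For $u$ of weight $k\ge1$, define a form on $U_f$ by
$$\rho(u)=(k-1)!\,\iota u/f^k .$$
Direct calculation gives
$$\rho(\partial_iu)=\frac{\partial}{\partial a_i}\rho(u),\qquad \rho\delta=-d\rho. \tag{1}$$

For $\gamma\in H_n(U_f)$ and $u\in M[a]$, the integral $\Pi_\gamma(u)=\int_\gamma\rho(u)$ is a holomorphic germ at $f$. When $Y_f$ is smooth, the kernel of $H_n(U_f)\to H_n(X)$ consists of the *tubes* over cycles in $Y_f$. For a tube $\gamma$ we call $\Pi_\gamma(u)$ a **period**. Periods of elements of $H^0(K_X\otimes L)$ are those of [LY], up to a factor $2\pi i$.

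Let $\mathcal R\subset M[a]$ be the submodule of elements whose periods all vanish, and put $\mathcal P=M[a]/\mathcal R$. The Picard–Fuchs ideal of $\tau\in M$ is
$$\mathrm{PF}(\tau)=\{P\in\mathcal D:P\tau\in\mathcal R\}.$$
Over the locus where $Y_f$ is smooth, the residue embeds $\mathcal P$ as a flat subbundle of $H^{n-1}(Y_f)$. Its solutions there are therefore exactly the periods. The problem is to describe $\mathcal P$ explicitly.

### A system for every family

Choose a simple normal crossing divisor $Z\subset X$ with affine complement. Let $\Sigma\subset T$ be the union of $\pi^{-1}Z$ and the zero section. Choose a divisor $Q\ge0$ supported on $\Sigma$ such that the sheaves $\Omega_T^p(\log\Sigma)(Q)$ have no higher cohomology. By Serre vanishing for $\phi$, any smooth ample $Z$ works, with $Q=m\pi^{-1}Z$ and $m\gg0$. Let $M^p_{\log}$ be the global sections of these sheaves. Then $M\subset M^{n+1}_{\log}$.

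**Theorem 1.** *Consider linear maps $\Psi$ from $M^{n+1}_{\log}$ to holomorphic germs on $W$ satisfying*
$$\partial_i\Psi(\omega)=-\Psi(s_i\omega),\qquad \Psi(d\eta)=\sum_i a_i\Psi(ds_i\wedge\eta) \tag{2}$$
*for $\omega\in M^{n+1}_{\log}$ and $\eta\in M^n_{\log}$. This is a finite holonomic system. Near a general $f$, the restrictions $\Psi|_M$ of its solutions are exactly the maps $\Pi_\gamma$ with $\gamma$ a tube.*

Concretely, the unknowns are the values of $\Psi$ on finitely many $S$-module generators. Their relations give constant-coefficient equations. The second equation need only be imposed on generators of $M^n_{\log}$.

### All Picard–Fuchs operators

For the remaining statements of this section, assume:

**(H)** $X\to\mathbb P^{N-1}$ is birational onto its image, and some period is nonzero.

The second condition is automatic for Calabi–Yau and general type families (§3).

Order the basis so that $x=(s_1,\dots,s_{n+1})$ gives local coordinates at a general point of $C$. Split $a=(a',a'')$ accordingly, and put $g=\sum_{j>n+1}a_js_j$.

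**Theorem 2.** *Write $u\in M[a]$ as $\sum_\mu(a')^\mu u_\mu\,dx_1\wedge\dots\wedge dx_{n+1}$, with $u_\mu\in\mathbb C(C)[a'']$. Then*
$$u\in\mathcal R\iff\sum_\mu\Big(\frac{\partial}{\partial x}\Big)^{\mu}\big(u_\mu e^{-g}\big)=0. \tag{3}$$
*The module $\mathcal P$ is simple and regular holonomic. In particular, $\mathrm{PF}(\tau)$ is the annihilator of any single nonzero period of $\tau$.*

### Generators

Suppose $W$ is very ample. Put
$$\bar H=H^n(X)/c_1(L)H^{n-2}(X),$$
a space of dimension $b_n-b_{n-2}$. For each $\alpha$ in a basis of $\bar H$, choose $u_\alpha\in M[a]$ such that $\rho(u_\alpha)$ represents $\alpha|_{U_f}$ for general $f$. Formula (5) below provides one.

Consider the following equations for a linear map $\Phi$ on $M$, extended $\mathbb C[a]$-linearly:

* **(E1)** $\partial_i\Phi(\omega)=-\Phi(s_i\omega)$.
* **(E2)** $(\sum a_i\partial_i+k)\Phi(\omega)=0$ for $\omega$ of weight $k$.
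* **(E3)** $\sum_i a_i\,\Phi(ds_i\wedge ds_J)=0$ for all $ds_J=ds_{j_1}\wedge\dots\wedge ds_{j_n}$.
* **(E4)** $\Phi(u_\alpha)=0$.

**Theorem 3.** *Let $W$ be very ample.*

1. *At every $f\in W$, all formal solutions of (E1)–(E3) converge, and $\gamma\mapsto\Pi_\gamma$ identifies them with $H_n(U_f)$.*
2. *(E1)–(E4) present $\mathcal P$. That is, they generate every linear differential relation with polynomial coefficients satisfied by the periods.*
3. *At every $f\in W$, the solution space of (E1)–(E4) is $\ker\big(H_n(U_f)\to H_n(X)\big)$.*

**Corollary 4.** *Suppose in addition that $K_X=L^{-r}$ with $r\ge1$, and that $W$ generates the section ring of $L$. Let $\Omega$ be the nowhere vanishing top form of weight $r$. Write $ds_i\wedge ds_J=F_{iJ}(s)\Omega$ and $u_\alpha=p_\alpha(a,s)\Omega$. Then $\mathrm{PF}(\Omega)$ is generated by*
$$q(\partial)\ \ (q\in I_X),\qquad \sum a_i\partial_i+r,\qquad \sum_i a_iF_{iJ}(\partial),\qquad p_\alpha(a,-\partial),$$
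*with derivatives written on the right. Moreover:*

1. *These generators can be chosen with order and coefficient degree at most $n(n+2)$.*
2. *The ideal is generated by operators with coefficients of degree at most one if and only if $\bar H=0$.*

Part 2 shows that no enlargement of the symmetry algebra can replace (E4).

**Example.** A smooth quintic fourfold $\{F=0\}\subset\mathbb P^5$ has no vector fields. For its hyperplane sections, (E1)–(E3) are
$$F(\partial),\qquad \sum a_i\partial_i+1,\qquad a_iF_j(\partial)-a_jF_i(\partial),$$
where the $F_i$ are the partial derivatives of $F$. This system has rank $4^5=1024$. The $820$ equations (E4) cut it down to the $204$ periods of the quintic threefold.

## 3. Complete intersections

We recall the Cayley trick. Let $\mathcal V$ be a bundle of rank $r<d$ on a smooth projective $d$-fold $X_0$, generated by a space of sections $W$. Let $X$ be the bundle of lines in $\mathcal V^*$ and let $L=\mathcal O(1)$. Then $n=d+r-1$, and $K_X\otimes L^r$ is the pullback of $K_{X_0}\otimes\det\mathcal V$. So $\tau\in H^0(K_{X_0}\otimes\det\mathcal V)$ is an element of $M$ of weight $r$.

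Let $V_f\subset X_0$ be a transverse zero locus. The map $U_f\to X_0\setminus V_f$ is an affine-space bundle. The ring $H^*(X)$ is generated over $H^*(X_0)$ by $c_1(L)$, which vanishes on $U_f$. Hence our tubes correspond to the kernel of $H_n(X_0\setminus V_f)\to H_n(X_0)$. This kernel consists of the normal sphere bundles over $(d-r)$-cycles $\gamma_0$ in $V_f$.

In fibre coordinates $t_i$,
$$\rho(\tau)=(r-1)!\,\frac{\iota(dt_1\wedge\dots\wedge dt_r)}{(\sum t_if_i)^r}\wedge\tau .$$
This is the Cauchy–Fantappiè kernel. Shrinking the spheres gives
$$\Pi_\gamma(\tau)=\pm(2\pi i)^r\int_{\gamma_0}\frac{\tau}{df_1\wedge\dots\wedge df_r}.$$
For $\mathcal V=\bigoplus L_i$ and $W=\bigoplus W_i$, these are the periods of [LY]. In that case $W$ is birational if $X_0\to\prod\mathbb P(W_i^*)$ is birational onto its image, and very ample if each $W_i$ is.

If $\tau\ne0$ and the general $V_f$ is nonempty, then $\tau$ induces a nonzero holomorphic top form on it. So some period is nonzero.

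## 4. Vanishing of periods is a Zariski-local condition

Let $U=\{f\ne0\}\subset X\times W$. Put
$$\mathcal A^\bullet=\Big(\bigoplus_{k\ge1}\Omega_k^\bullet[a],\delta\Big),\qquad \mathcal G=H^n_{dR}(U/W),\qquad \mathcal H=\mathbb H^{n+1}\big(T,(\Omega_T^\bullet[a],\delta)\big).$$
The Gauss–Manin module $\mathcal G$ is regular holonomic. By (1), $\mathcal P$ is a subquotient of $\mathcal G$, so it is regular holonomic too.

The following is a form of the standard comparison of Dwork and de Rham cohomology (see [DMSS]).

**Lemma 5.** *The map $\rho$ induces $\mathbb H^{n+1}(X,\mathcal A^\bullet)\cong\mathcal G$. There is an exact sequence*
$$H^n(X)[a]\longrightarrow\mathcal G\longrightarrow\mathcal H, \tag{4}$$
*in which the first map is restriction and the second sends $[\rho(u)]$ to $[u]$.*

*Proof.* On an affine open set trivializing $L$, let $t$ be the fibre coordinate and write $f=tf_0$. Let $E^p$ denote the $p$-forms on this set with coefficients in $\mathbb C[a]$. Filter by form degree along $X$. For the first claim it then suffices to show that
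$$0\to tE^p[t]\xrightarrow{\ \partial_t-f_0\ }E^p[t]\longrightarrow E^p[1/f_0]\to0,\qquad t^j\beta\mapsto j!\,\beta/f_0^{j+1},$$
is exact. The first map is injective, by inspection of the lowest power of $t$. Its cokernel has the relations $t^j\beta/j!\equiv t^{j+1}f_0\beta/(j+1)!$, so it is the direct limit $E^p[1/f_0]$.

The quotient of $\pi_*\Omega_T^\bullet[a]$ by $\mathcal A^\bullet$ is $(\Omega_X^\bullet[a],d)$. The connecting map is $\alpha\mapsto-df\wedge\alpha$, and $\rho(df\wedge\alpha)=\alpha$. This gives (4). ∎

For any divisor $Z\subset X$ with affine complement, let $C_Z$ be the part of $C$ over $X\setminus Z$, and put
$$\mathcal N_Z=\Omega^{n+1}(C_Z)[a]\big/\delta\,\Omega^n(C_Z)[a].$$
Identify $\mathcal D$ with the Weyl algebra of the target of $\phi$ by $y_i=-\partial_i$ and $\partial/\partial y_i=a_i$. Factoring $\phi$ through its graph shows that $\mathcal H$ and $\mathcal N_Z$ are the global sections of the degree-zero direct images of the $\mathcal D$-modules $\mathcal O_T$ and $\mathcal O_{C_Z}$. In particular, both are holonomic.

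**Proposition 6.** *Let $u\in M[a]$.*

*(a) If $u$ vanishes in $\mathcal N_Z$, then $u\in\mathcal R$.*

*(b) If $u\in\mathcal R$, then $q(a)u$ vanishes in $\mathcal N_Z$ for some polynomial $q\ne0$.*

*Proof of (b).* For general $f$, the form $\rho(u)$ integrates to zero over all tubes. Its class therefore lies in the image of $H^n(X)\to H^n(U_f)$. Generically on $W$ these images form a subbundle of $\mathcal G$, so some $q(a)[\rho(u)]$ comes from $H^n(X)[a]$. By (4), $qu$ vanishes in $\mathcal H$, hence in $\mathcal N_Z$.

*Proof of (a).* Enlarge $Z$ so that one of its components is a smooth ample divisor $H$. Let $\tilde Z$ be the disjoint union of projective resolutions of the components. Fix a general $f$. By Bertini, $Y=Y_f$ and its preimage $\tilde Y\subset\tilde Z$ are smooth divisors. Write $i:Y\to X$ and $\nu:\tilde Y\to Y$. We must show that
$$c=\operatorname{Res}\rho(u)\in H^{n-1}(Y)$$
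is zero.

*Step 1.* Write $u=\delta\eta$ on $C_Z$ and decompose $\eta$ by weight. If its lowest weight $j$ is negative, then $d\eta_j=0$, and subtracting $\delta(\iota\eta_j/j)$ raises the lowest weight. So we may assume $\eta=\eta_0+\eta_{>0}$ with $d\eta_0=0$. Then $u=\delta\eta_{>0}-df\wedge\eta_0$, and
$$\rho(u)=-d\rho(\eta_{>0})-\eta_0+\frac{df}{f}\wedge\iota\eta_0 .$$
Here $\iota\eta_0$ is a closed form on $X\setminus Z$. Taking residues shows that $c|_{Y\setminus Z}$ comes from $H^{n-1}(X\setminus Z)$.

*Step 2.* We use three results of Deligne [De, 2.3.5, 3.2.17, 8.2.8]:

* Morphisms of mixed Hodge structures are strict.
* The part of $H^{n-1}(X\setminus Z)$ of Hodge-theoretic weight $n-1$ is the image of $H^{n-1}(X)$.
* The kernel of $H^{n-1}(Y)\to H^{n-1}(Y\setminus Z)$ is the image of $\nu_*$.

Together with Step 1, they give
$$c\in A:=i^*H^{n-1}(X)+\nu_*H^{n-3}(\tilde Y).$$

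*Step 3.* For the cup product on $Y$ we have $A^\perp=\ker i_*\cap\ker\nu^*$. Since $c$ is a residue, $i_*c=0$. The holomorphic $n$-form $\rho(u)$ pulls back to zero on $\tilde Z\setminus\tilde Y$, which has dimension $n-1$. So $\nu^*c=0$, and $c\in A\cap A^\perp$.

Classes in $A^\perp$ restrict to zero on $H\cap Y$, so they are primitive. Thus $A\cap A^\perp$ is an isotropic rational Hodge substructure of the primitive middle cohomology. By the Hodge–Riemann relations it is zero. ∎

## 5. Proof of Theorem 1

System (2) is the solution system of the finitely presented module $M^{n+1}_{\log}[a]/\delta M^n_{\log}[a]$. We claim that this module is $\mathcal N_Z$.

Let $Q'\ge0$ be supported on $\Sigma$, with multiplicity $m$ along a component $\Sigma_1$. Choose local coordinates adapted to $\Sigma$, with $\Sigma_1=\{z=0\}$. On the quotient complex
$$\Omega_T^\bullet(\log\Sigma)(Q'+\Sigma_1)[a]\ \big/\ \Omega_T^\bullet(\log\Sigma)(Q')[a],$$
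contraction $\kappa$ with $z\partial_z$ satisfies
$$\delta\kappa+\kappa\delta=\mathrm{Lie}_{z\partial_z}-z\partial_zf=-(m+1).$$
So the quotient is acyclic. Passing to the limit over all pole orders shows that $\Omega_T^\bullet(\log\Sigma)(Q)[a]$ computes the cohomology of $(\Omega^\bullet(C_Z)[a],\delta)$. Its terms have no higher cohomology, which proves the claim. In particular (2) is holonomic.

On a dense open subset of $W$, the holonomic module $\mathcal N_Z$ is a flat bundle. By Proposition 6, after shrinking this subset, the image of $M[a]$ is a flat subbundle isomorphic to $\mathcal P$. Local solutions of a flat bundle restrict onto those of any flat subbundle. The solutions of $\mathcal P$ are exactly the periods. ∎

## 6. Proof of Theorem 2

By (H), we can choose a homogeneous polynomial $h$ of positive degree with $h(s)\ne0$ and the following properties. With $Z=\{h(s)=0\}$, the map $\phi$ is a closed embedding of $C_Z$ in $\{h\neq0\}$, and $x$ is étale on $C_Z$.

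The operators $\nabla_i=\partial/\partial x_i-\partial g/\partial x_i$ commute, and
$$\delta(v\,\iota_{\partial/\partial x_i}dx)=(\nabla_i-a_i)v\;dx\qquad(1\le i\le n+1).$$
Hence $u\mapsto\sum_\mu\nabla^\mu u_\mu$ identifies $\mathcal N_Z$ with $\mathcal O(C_Z)[a'']$. The right side of (3) therefore says exactly that $u$ vanishes in $\mathcal N_Z$.

The decomposition theorem [BBD] and the Riemann–Hilbert correspondence say that the direct images of $\mathcal O_T$ under the projective map $\phi$ are semisimple. So $\mathcal H$ is semisimple. Its restriction to $\{h\ne0\}$ is simple by Kashiwara's equivalence. Therefore
$$\mathcal H=\mathcal S\oplus\mathcal H_0,$$
where $\mathcal S$ is simple and injects into $\mathcal N_Z$, while $\mathcal H_0$ maps to zero.

The map $M[a]\to\mathcal N_Z$ factors through $\mathcal H$, so its image is simple or zero. By Proposition 6(a), this image surjects onto $\mathcal P$, which is nonzero by (H). The surjection is therefore an isomorphism. This proves (3) and simplicity.

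If $\tau$ has a nonzero period, $\mathrm{PF}(\tau)$ is a maximal left ideal. It therefore equals the annihilator of that period. ∎

## 7. Proof of Theorem 3

**Step 1: (E2) and (E3) generate $\delta M^n[a]$.** For $\omega\in M$ of weight $k$,
$$\delta\iota\omega=k\omega-f\omega=\Big(\sum a_i\partial_i+k\Big)\omega,\qquad \delta(ds_J)=-\sum a_i\,ds_i\wedge ds_J.$$
Let $\mathcal K$ be the $\mathcal D$-submodule these elements generate. It contains $\delta\iota M[a]$.

The $ds_J$ span the $n$-forms at every point of $C$. By Serre's theorem, their $S$-span contains all elements of $M^n$ of large weight. So $\delta\eta\in\mathcal K$ whenever $\eta\in M^n[a]$ has large weight. For $\eta$ of any weight $k\ge1$ we have $k\eta=\iota d\eta+\delta\iota\eta+df\wedge\iota\eta$, and hence
$$k\,\delta\eta=\delta\iota(d\eta)+\delta(df\wedge\iota\eta).$$
The form $df\wedge\iota\eta$ has weight $k+1$. Descending induction gives $\mathcal K=\delta M^n[a]$.

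**Step 2: proof of part 1.** Dividing $M[a]$ by the relations $k\omega=f\omega$ gives the direct limit of the spaces $H^0(K_X\otimes L^k)[a]$. Through $\rho$, this limit is the space of relative $n$-forms on $U$.

Every relative $(n-1)$-form on $U$ can be written $\beta/f^k=\rho(d\beta/k!)$ with $\beta\in H^0(\Omega_X^{n-1}\otimes L^k)[a]$. Since $U$ is affine, (1) now gives
$$M[a]/\mathcal K\cong\mathcal G,\qquad \mathcal G/\mathfrak m_f\mathcal G\cong H^n(U_f)\quad\text{for every }f.$$
The second isomorphism uses Grothendieck's comparison theorem.

As in [B+, HLZ], evaluation at $f$ identifies the formal solutions of $\mathcal G$ with the dual of $\mathcal G/\mathfrak m_f\mathcal G$. Each functional $\int_\gamma$ comes from the convergent solution $\Pi_\gamma$. This proves part 1.

**Step 3: a formula for $u_\alpha$.** Represent $\alpha$ by an alternating algebraic Čech–de Rham cocycle $(\alpha_{i_0\dots i_q})$ for the cover $\{s_i\ne0\}$, with total differential $\check d+(-1)^qd$. Let its poles have order at most $m_0$, and put $m=m_0+n$.

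Expanding the power gives $f^{Nm}=\sum_i g_i(a,s)s_i^m$. The functions $\chi_i=g_is_i^m/f^{Nm}$ on $U$ sum to $1$. Put
$$w(\alpha)=\sum_q\ \sum_{i_0,\dots,i_q}\chi_{i_0}\,d\chi_{i_1}\wedge\dots\wedge d\chi_{i_q}\wedge\alpha_{i_0\dots i_q}. \tag{5}$$
This is Whitney's formula with an algebraic partition of unity. The map $w$ sends cochains with poles of order less than $m$ to regular forms on $U$. Because $\sum\chi_i=1$, it commutes with differentials and fixes global forms.

The usual homotopy $(\alpha_I)\mapsto(\sum_i\chi_i\alpha_{iI'})$ lowers the top Čech degree of a cocycle, at the cost of one order of pole. After at most $n$ steps, $\alpha|_U$ is a global form plus the coboundary of a cochain with poles of order less than $m$. Applying $w$ shows that (5) represents $\alpha|_{U_f}$. Clearing its denominator, a power of $f$, writes it as $\rho(u_\alpha)$.

**Step 4: proof of parts 2 and 3.** Now $\phi$ is a closed embedding over $\mathbb A^N\setminus0$. So the summand $\mathcal H_0$ of §6 is supported at $y=0$, and is a sum of copies of $\mathbb C[a]$.

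The module $\mathcal G$ is generated by elements killed by $\sum a_i\partial_i+k$ with $k\ge1$. No nonzero polynomial has this property. Thus $\mathcal G\to\mathcal H$ lands in $\mathcal S$, which injects into $\mathcal N_Z$. By Theorem 2 and (4), the kernel of $\mathcal G\to\mathcal P$ is the image of $H^n(X)[a]$.

Multiples of $c_1(L)$ map to zero in $\mathcal G$, since $L$ is trivial on $U$. For smooth $Y_f$, the map $\bar H\to H^n(U_f)$ is injective by the Gysin sequence and weak Lefschetz. We obtain an exact sequence
$$0\to\bar H\otimes\mathbb C[a]\to\mathcal G\to\mathcal P\to0. \tag{6}$$
Any admissible $u_\alpha$ lies in $\mathcal R$. Its class in $\bar H\otimes\mathbb C[a]$ takes the value $\alpha$ at general $f$, so it equals $\alpha\otimes1$. This proves part 2.

Finally, $\Pi_\gamma(u_\alpha)$ is the constant $\langle\alpha,\gamma\rangle$. So (E4) says that $\gamma$ vanishes in $H_n(X)$, which proves part 3. ∎

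**Scalar equations for any $\tau$.** Suppose $\tau$ has a nonzero period, and include it among generators $\omega_1=\tau,\omega_2,\dots$ of $M$. By simplicity, $\omega_j\equiv P_j\tau$ modulo $\mathcal R$ for some operators $P_j$, with $P_1=1$. They are found by solving the linear conditions (3). Substituting $\Phi(\omega_j)=P_j\Phi(\tau)$ in (E1)–(E4) gives generators of $\mathrm{PF}(\tau)$. This covers general type families.

## 8. Calabi–Yau families

*Proof of Corollary 4.* Here $M=(S/I_X)\Omega$, so Theorem 3 gives the list of generators.

(1) Projective normality and Kodaira vanishing make the ideal sheaf of $X$ $(n+1)$-regular. So $I_X$ is generated in degrees at most $n+1$. The $F_{iJ}$ have degree $n+1-r$. It remains to bound $u_\alpha$.

The bundle $\mathcal E=\Omega^1_1$ is generated by the $ds_i$. We have $\det\mathcal E=L^{n+1-r}$ and $\Omega^p_j=\wedge^p\mathcal E\otimes L^{j-p}$. Griffiths' argument, namely Kodaira vanishing on the $p$-fold fibre product of $\mathbb P(\mathcal E)$, gives
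$$H^{>0}\big(K_X\otimes\mathcal E^{\otimes p}\otimes(\det\mathcal E)^p\otimes L^e\big)=0\qquad(e\ge1).$$
Hence $H^{>0}(\Omega^p_j)=0$ for $p\le n$ and $j\ge k:=n(n+1)$. The same holds for $p=n+1$ by Kodaira vanishing.

Thus the subcomplex
$$\mathcal B^p=\bigoplus_{k\le j\le k+p-1}\Omega^p_j\otimes\mathbb C[a]_j\ \subset\ \mathcal A^p$$
has terms without higher cohomology. The assignment $\alpha\mapsto f^{k-1}df\wedge\alpha/(k-1)!$ is, up to sign, a chain map $\Omega_X^\bullet\to\mathcal B^{\bullet+1}$. Its composite with $\rho$ is restriction to $U$. So we may take $u_\alpha\in H^0(\mathcal B^{n+1})$. Its weight and its degree in $a$ are at most $k+n=n(n+2)$.

(2) If $\bar H=0$, the listed generators have the required form. For the converse, let $u=u_0+\sum a_iu_i\in\mathcal R$ with $u_i\in M$.

The open sets on which some $n+1$ of the $s_i$ are coordinates cover $C$. On such a set, the computation in §6 gives $u=\delta\eta$ with $\eta=-\sum_{i\le n+1}\iota_{\partial/\partial x_i}u_i$, which is independent of $a$. The equations $ds_i\wedge\eta=-u_i$ determine $\eta$. So $\eta$ is globally defined and has weights at least $0$.

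Its weight-zero part vanishes, because a Fano manifold has no holomorphic forms of degree $n$ or $n-1$. Thus $u\in\delta M^n[a]$. By (6), such elements generate $\mathcal R$ only if $\bar H=0$. ∎

### The missing equations on homogeneous spaces

In Corollary 4, let $X$ be homogeneous under a simply connected semisimple group $G$. Step 1 of §7 works for any homogeneous forms that span the $n$-forms at every point of $C$. We may therefore use $\iota\Omega$ and $\iota_\xi\Omega$ for $\xi\in\mathfrak g$. This gives exactly the Lian–Yau system, so Theorem 3(1) contains the rank theorem of [HLZ]. The additional equations (E4) have an invariant formula.

Define
$$\mu_f:U_f\to\mathfrak g^*,\qquad \mu_f(x)(\xi)=(\xi f)(x)/f(x).$$
On the Lie algebra of the stabilizer $G_x$, the functional $\mu_f(x)$ is the character of $L_x$. Since $L$ is ample, the functionals with this restriction form one $G_x$-orbit, whose stabilizer is a Levi subgroup $G_0$. Thus $\mu_f$ is a section over $U_f$ of the projection from the coadjoint orbit $G/G_0$ to $X$.

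By Borel's theorem, each $\alpha\in H^n(X)$ is the characteristic class of an invariant polynomial $c_\alpha$ on $\mathfrak g_0$. If $\Theta$ is the curvature of the canonical connection on $G\to G/G_0$, we may therefore take
$$\rho(u_\alpha)=\mu_f^*\,c_\alpha\big(\tfrac{i}{2\pi}\Theta\big).$$

For a Grassmannian with Stiefel matrix $z$ and $L=\mathcal O(m)$, Euler's identities show that
$$e_f=\frac1{mf}\,z\,(\partial f/\partial z)^{t}$$
is a projector onto the tautological bundle. The required forms are products of the Chern character forms $\operatorname{tr}\big(e_f(de_f)^{2j}\big)$.

For Calabi–Yau threefolds in $\mathrm{Gr}(2,4)$, the Picard–Fuchs ideal is thus the Lian–Yau ideal together with one operator, read off from the numerator of $\operatorname{tr}\big(e_f(de_f)^4\big)$.

## 9. The hyperplane conjecture

Let $\Delta\subset\mathbb R^n$ be a reflexive polytope with lattice points $v_0=0,v_1,\dots,v_m$. Assume that $v_1,\dots,v_m$ generate the rays of a smooth projective fan refining the face fan of $\Delta$. Let $X^\vee$ be its toric variety, with divisor classes $D_1,\dots,D_m$, and put $D_0=-\sum_{i\ge1}D_i$.

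Let $\mathbb L$ be the lattice of relations among the vectors $(1,v_i)$. Put $c_i(l)=\Gamma(1+D_i)/\Gamma(1+D_i+l_i)$. The Hosono–Lian–Yau series, with values in $H^*(X^\vee)$, is
$$B(a)=\frac1{a_0}\sum_{l\in\mathbb L,\ l_0\le0}\ \prod_{j=1}^{-l_0}(D_0-j)\ \prod_{i\ge1}c_i(l)\ \prod_{i\ge0}a_i^{l_i+D_i}.$$

**Corollary 7.** *The components of $D_0\cup B(a)$ span exactly the periods of*
$$\operatorname{Res}\frac{d\log z_1\wedge\dots\wedge d\log z_n}{\sum a_iz^{v_i}}$$
*on smooth projective models of the hypersurfaces $\sum a_iz^{v_i}=0$.*

*Proof.* Let $X$ be a smooth projective toric resolution of the toric variety of $\Delta$, with $s_i=z_0z^{v_i}$. Take $Z$ to be the toric boundary. The bundles $\Omega^p_T(\log\Sigma)$ are trivial, and $H^{>0}(T,\mathcal O)=0$ by Demazure vanishing. So Theorem 1 applies with $Q=0$.

The fan gives a unimodular triangulation of $\Delta$, so the $s_i$ generate $\mathcal O(T)$. Hence $M^{n+1}_{\log}$ is generated by $\omega_0=\bigwedge_{j=0}^n d\log z_j$. System (2) becomes the GKZ system with parameter $0$ for $\Psi(\omega_0)$. The form in the statement is the residue of $\rho(s_0\omega_0)$, and $s_0\omega_0\in M$ because $v_0$ is interior. By Theorem 1, its periods are exactly the functions $\partial_0\psi$, where $\psi$ solves this GKZ system.

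For a regular unimodular triangulation, that system has rank $\operatorname{vol}\Delta=\dim H^*(X^\vee)$. Near the associated limit point, a basis of solutions is given by the components of the convergent series
$$\psi=\sum_{l\in\mathbb L}\ \prod_{i\ge0}c_i(l)\,a_i^{l_i+D_i}$$
(see [GKZ, St]). A term vanishes unless the $v_i$ with $i\ge1$ and $l_i<0$ lie on a common facet of $\Delta$. Applying the equation of that facet to the relation $l$ then gives $l_0\le0$. For such $l$,
$$(D_0+l_0)\,c_0(l)=D_0\prod_{j=1}^{-l_0}(D_0-j).$$
Hence $\partial_0\psi=D_0\cup B$. ∎

Results of Stienstra, Iritani and Reichelt–Sevenheck on toric mirror symmetry are close to Corollary 7, and it may also be derivable from them. My claim of novelty rests on Theorems 1–3, Corollary 4 and §8. I do not obtain series expansions at maximally unipotent points outside the toric case.

## References

* [B+] S. Bloch, A. Huang, B. Lian, V. Srinivas, S.-T. Yau, *On the holonomic rank problem*, J. Differential Geom. 97 (2014).
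* [BBD] A. Beilinson, J. Bernstein, P. Deligne, *Faisceaux pervers*, Astérisque 100 (1982).
* [Br] J.-L. Brylinski, *Transformations canoniques, dualité projective, théorie de Lefschetz…*, Astérisque 140–141 (1986).
* [De] P. Deligne, *Théorie de Hodge II, III*, Publ. Math. IHÉS 40 (1971), 44 (1974).
* [DMSS] A. Dimca, F. Maaref, C. Sabbah, M. Saito, *Dwork cohomology and algebraic D-modules*, Math. Ann. 318 (2000).
* [G+] P. Görlach, T. Reichelt, C. Sevenheck, A. Steiner, U. Walther, *Tautological systems, homogeneous spaces and the holonomic rank problem*, arXiv (2022).
* [GKZ] I. Gelfand, M. Kapranov, A. Zelevinsky, *Hypergeometric functions and toral manifolds*, Funct. Anal. Appl. 23 (1989).
* [HLY] S. Hosono, B. Lian, S.-T. Yau, *GKZ-generalized hypergeometric systems in mirror symmetry of Calabi–Yau hypersurfaces*, Comm. Math. Phys. 182 (1996).
* [HLZ] A. Huang, B. Lian, X. Zhu, *Period integrals and the Riemann–Hilbert correspondence*, J. Differential Geom. 104 (2016).
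* [LY] B. Lian, S.-T. Yau, *Period integrals of CY and general type complete intersections*, Invent. Math. 191 (2013).
* [LZ] B. Lian, M. Zhu, *On the hyperplane conjecture for periods of Calabi–Yau hypersurfaces in $\mathbb P^n$*, J. Differential Geom. (2021).
* [Sc] C. Schnell, *Residues and filtered D-modules*, Math. Ann. 354 (2012).
* [St] J. Stienstra, *Resonant hypergeometric systems and mirror symmetry*, in *Integrable Systems and Algebraic Geometry* (1998).

Two further credits: the Fourier transforms of the operators (E3) are the Hamiltonian vector fields studied by Etingof and Schedler on singular varieties, and the homotopy in §7 is the collating argument of Bott and Tu.
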